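\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dG}{d\Gamma}
\def\supp{\operatorname{supp}}
\def\Ran{\operatorname{Ran}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\begin{document}
\title{Screening of the impurity spin in the multichannel Kondo model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the spin $1/2$ Kondo model with any number $k$ of channels and weak
antiferromagnetic coupling we prove that the impurity spin is screened. Its
ground state autocorrelation decays at least like $\tau^{-4/(k+2)}$, which for
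$k\geq2$ is the rate predicted by Affleck and Ludwig.
\end{abstract}

\textbf{Mathematics Subject Classification (2020)}. 81T17, 82B10, 81R10 \\

\textbf{keywords}. multichannel Kondo model, screening, ground state, current
algebra, renormalization group

\section{Introduction}
\label{sec:intro}

In 1980 Nozi\`eres and Blandin \cite{NB80} studied a spin $1/2$ which is coupled
antiferromagnetically, with strength $J$, to $k$ identical bands of conduction
electrons. For $k=1$ this is the model of Kondo \cite{K64}. There scaling
arguments \cite{A70}, the numerical renormalization group \cite{W75}, and the
Bethe ansatz \cite{A80,W80} all indicate that the spin is screened below an
energy which is exponentially small in $1/J$. Nozi\`eres and Blandin argued that
for $k\geq2$ the spin is overscreened and that a non-trivial fixed point governs
the low energy behavior. The Bethe ansatz \cite{AD84,TW84} gives a magnetization
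of order $h^{2/k}$ in a small field $h$, with an additional logarithm if $k=2$.
The conformal field theory of Affleck and Ludwig \cite{Af90,AL91} assigns to the
spin the dimension $2/(k+2)$. See \cite{EK92} for a solvable anisotropic case and
\cite{PBM26} for recent numerical work.

These methods do not give proofs for electrons on a lattice. The Bethe ansatz
requires a linear dispersion relation and a special cut-off, and the conformal
approach starts from a hypothesis about the end point of the renormalization
flow. In the mathematical literature one finds hierarchical versions of the one
channel model \cite{BGJ15,GJ15}, whose flow is an explicit map that is studied
numerically. There are also results on the spin-boson model \cite{SD85}, which
bosonization relates to an anisotropic one channel model. We know of no published
proof of screening in the lattice Kondo model for any $k$. The obstacle is that
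the effective coupling grows, so that a small $J$ does not keep the flow in the
perturbative regime.

Here we prove screening for every $k$, for all small $J>0$, and for any bounded
band whose density of states is smooth and positive at the Fermi level. In every
ground state the autocorrelation of the spin at imaginary time $\tau$ is
$O((\xi/\tau)^{4/(k+2)})$ with $\xi=e^{C/J}$. The magnetization at zero
temperature is $O(h^{2/k})$ for $k\geq3$, $O(h\log(1/h))$ for $k=2$, and $O(h)$
for $k=1$. For $k\geq2$ these are exactly the predicted rates. We do not prove
the matching lower bounds, and in particular we do not show that the
susceptibility diverges for $k\geq2$.

One step of our proof parallels the argument by which Hasler and Herbst \cite{HH12} prove
uniqueness in the Feshbach renormalization analysis. They take an arbitrary
ground state, divide it into energy shells, and bound the $n$th shell by an
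effective coupling $a_n$ times the quantity being estimated. The sum over shells
is then absorbed because the tail of $\{a_n\}$ is small. We derive an inequality
of this kind, \eqref{eq:shell} below, and close it in the same way. No Feshbach
flow is available to supply the $a_n$. We define them instead as the low energy
norms of an operator $\Sigma$, the spin which the impurity stores according to the
conservation law for the spin current. The commutation relations of spin force
$a_n\to0$ as soon as one $a_n$ is less than $1/2$. This happens for small $J>0$,
because to first order $\Sigma$ is the impurity spin times $1-k\rho J/2$, where
$\rho$ is the density of states.

The factor $1-k\rho J/2$ is the Knight shift of perturbation theory, see
\cite{BA98}. The gap between $0$ and $1/2$ is reminiscent of the jump of the
magnetization in the inverse square Ising model \cite{ACCN88}. The exponent comes
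from an inequality version of the computation of dimensions by Knizhnik and
Zamolodchikov \cite{KZ84}.

Section~\ref{sec:abst} contains the general estimate, Theorem~\ref{thm:abstract}.
Its hypotheses are verified for the Kondo model in Section~\ref{sec:app}, where
the results above are stated as Theorem~\ref{thm:kondo}. Two facts about free
fermions are deferred to the Appendix.

\section{An Abstract Result}
\label{sec:abst}

Let $H$ be a self-adjoint operator in a Hilbert space $\HH$ with
$\inf\sigma(H)=0$, and put $E_n:=1_{[0,2^{-n}]}(H)$ for integers $n\geq0$. We
write $A(t):=e^{itH}Ae^{-itH}$ and $A[g]:=\int g(t)A(t)\,dt$. Fix
$\Delta\in(0,1)$ and $M\geq1$. In this section $C$ and $c$ denote positive
constants which depend only on $\Delta$ and $M$.

By a vector operator we mean a triple $X=(X^1,X^2,X^3)$ of symmetric operators on
$D(H)$ with $\|X^aE_0\|\leq M$. We write $E_0X^a$ for $(X^aE_0)^*$, so that
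products such as $E_0X^a[g]Y^bE_0$ are bounded operators. The numbers
$$
\|X\|_n:=\max_{\ee\in\R^3,\ |\ee|=1}\|E_n(\ee\cdot X)E_n\|
$$
are non-increasing in $n$.

Suppose that for $f\in C_0^\infty((0,1))$ and $a=1,2,3$ we are given bounded
operators $j^a(f)$, the currents, which depend linearly and norm continuously on
$f$ and satisfy
\begin{equation}\label{eq:cov}
e^{itH}j^a(f)e^{-itH}=j^a(e^{-itq}f).
\end{equation}
Here $q$ is the argument of $f$. By \eqref{eq:cov}, $j^a(f)$ lowers the energy by
an amount in $\supp f$, its adjoint raises the energy by such an amount, and
$j^a(f)e^{-sH}=e^{-sH}j^a(e^{-sq}f)$ for $s\geq0$. To each $f$ we associate
\begin{equation}\label{eq:Fg}
F(t):=\int f(q)e^{itq}\,dq,\qquad g:=-F'\,1_{(0,\infty)} .
\end{equation}
In expressions with the antisymmetric symbol $\epsilon_{abc}$ we sum over $c$.

\begin{theorem}\label{thm:abstract}
Let $\Sigma$ and $X$ be vector operators. Assume the following for all $f$, all
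$a,b$, and all $\Phi\in\Ran E_0$.
\begin{itemize}
\item[(a)] $\Delta\sum_a\|j^a(f)\Phi\|^2\leq\|f\|_2^2\,\la\Phi,H\Phi\ra$.
\item[(b)] $\|j^a(f)^*\Phi\|^2\leq\|j^a(f)\Phi\|^2+M\|q^{1/2}f\|_2^2\,\|\Phi\|^2$.
\item[(c)] For $Y=\Sigma$ and for $Y=X$,
$$
\big\|E_0\big([\,j^a(f)+\Sigma^a[g],\,Y^b\,]-iF(0)\epsilon_{abc}Y^c\big)E_0\big\|
\leq M\|F''\|_1 .
$$
\item[(d)] $2\|\Sigma\|_{n_0}\leq1-\lambda$ for some $n_0\geq0$ and some
$\lambda\in(0,1/2]$.
\end{itemize}
Then $\|X\|_n\leq e^{C(n_0+1/\lambda)}\,2^{-\Delta n}$ for all $n\geq0$.
\end{theorem}

Put $a_n:=\|\Sigma\|_n$. We need two lemmas, neither of which uses (d). The first
one takes us through the scales at which $a_n$ is not small.

\begin{lemma}\label{lem:gap}
If $0<\eta\leq1$ and $m\geq n+C/\eta$, then $2a_m\leq(2a_n)^2+\eta$.
\end{lemma}

\begin{proof}
Suppose $m\geq n$ and $2a_m>(2a_n)^2+\eta$. Then there are a unit vector
$\Psi\in\Ran E_m$ and an oriented orthonormal basis $\ee_1,\ee_2,\ee_3$ with
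$$
b:=2\la\Psi,\ee_3\cdot\Sigma\,\Psi\ra>(2a_n)^2+\eta .
$$
Put $\Sigma^\pm:=(\ee_1\pm i\ee_2)\cdot\Sigma$ and
$j^+:=(\ee_1+i\ee_2)\cdot j$. Let $\mu_\pm$ be the spectral measure of $H$ for
the vector $\Sigma^\pm\Psi$. Its total mass is at most $C$. For $y>0$ define
$$
W(y):=\int\frac{y}{y+x}\,d\mu_-(x),\qquad\text{so that}\qquad
yW'(y)=\int\frac{yx}{(y+x)^2}\,d\mu_-(x)\leq C .
$$
Since $\|E_n\Sigma^-\Psi\|\leq2a_n$, we have
\begin{equation}\label{eq:W}
W(y)\leq(2a_n)^2+C2^ny .
\end{equation}

Fix $f_*\in C_0^\infty((1,2))$ with $f_*\geq0$ and $\int f_*=1$. For
$2^{-m}\leq y\leq1/2$ take $f(q)=y^{-1}f_*(q/y)$. Then $\|F''\|_1\leq Cy$, and
(c) gives
\begin{equation}\label{eq:ward+-}
b=\la\Psi,[j^+(f),\Sigma^-]\Psi\ra+\la\Psi,[\Sigma^+[g],\Sigma^-]\Psi\ra+O(y).
\end{equation}
All $j^a(f)\Psi$ vanish. Hence $\|j^+(f)^*\Psi\|\leq C$ by (b), and this vector
has energy in $[y,3y]$. The first term on the right of \eqref{eq:ward+-} is
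therefore bounded by $C\mu_-([y,3y])^{1/2}\leq C(yW'(y))^{1/2}$.

In the second term we replace $e^{-itH}\Psi$ by $\Psi$. The error is at most
$C2^{-m}\int|tg(t)|\,dt\leq C2^{-m}/y$, and what remains is
$$
\int G(-x/y)\,d\mu_-(x)-\int G(x/y)\,d\mu_+(x),\qquad
G(x/y):=\int g(t)e^{itx}\,dt .
$$
The function $G$ depends only on $f_*$. It is Lipschitz, $G(0)=1$, and
$|G(x)|\leq C/|x|$. For $x\geq0$ it follows that
$$
|G(-x)|\leq\frac1{1+x}+\frac{Cx}{(1+x)^2},
$$
while direct integration gives $G(x)=\int f_*(q)\,q(q+x)^{-1}dq\geq0$. Taking
real parts in \eqref{eq:ward+-} and dropping the term with $\mu_+$, we obtain
\begin{equation}\label{eq:ric}
b-W(y)\leq C(yW'(y))^{1/2}+C(y+2^{-m}/y).
\end{equation}

Let $y_0:=c\eta2^{-n}$ and $y_1:=2^{-m}/(c\eta)$ with $c$ small, and put
$U:=b-W-\eta/4$. If $y_1<y_0$, then \eqref{eq:W} and \eqref{eq:ric} show that
$\eta/2\leq U\leq C(yW')^{1/2}$ on $[y_1,y_0]$. Thus
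$y(1/U)'=yW'/U^2\geq1/C$ on this interval, and integration gives
$\log(y_0/y_1)\leq C/U(y_0)\leq C/\eta$. The bound $\log(y_0/y_1)\leq C/\eta$ is
trivial if $y_1\geq y_0$. In either case $m-n\leq C/\eta$, and the lemma follows
with a larger constant.
\end{proof}

The second lemma is the estimate by a sum over shells.

\begin{lemma}\label{lem:shell}
Let $Y=\Sigma$ or $Y=X$. There is a constant $C_1=C_1(\Delta,M)$ such that for
all $m\geq0$
\begin{equation}\label{eq:shell}
2^{\Delta m}\|Y\|_m\leq C_1\Big(1+\sum_{l<m}a_l\,2^{\Delta l}\|Y\|_l\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $r_n:=2^{-n}\big(1+\sum_{l\leq n}2^la_l\|Y\|_l\big)$. We first show that
\begin{equation}\label{eq:prod}
\|E_n[\Sigma^a[g],Y^b]E_n\|\leq Cr_n\qquad\text{if }\ \|F'\|_1\leq C
\ \text{ and }\ \|F''\|_1\leq C2^{-n}.
\end{equation}
This is clear for $n=0$. For $n\geq1$ we insert
$$
1=E_{n-1}+\sum_{l=0}^{n-2}(E_l-E_{l+1})+(1-E_0)
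$$
between the factors of $E_n\Sigma^a[g]Y^bE_n$. The first term contributes at most
$Ca_{n-1}\|Y\|_{n-1}$. Let $\Pi$ be one of the other projections. Its spectral
interval lies above $2^{-n}$ at a distance $d\geq2^{-l-2}$, respectively
$d\geq1/2$. Put $B:=E_n\Sigma^a\Pi$ and
$K:=\int_0^\infty e^{\tau H}Be^{-\tau H}d\tau$. Then $\|K\|\leq\|B\|/d$ and
$B(t)=i\partial_tK(t)$. An integration by parts gives
$\|B[g]\|\leq2\|F''\|_1\|B\|/d$. So the $l$th shell contributes at most
$C2^{l-n}a_l\|Y\|_l$, and $1-E_0$ contributes at most $C2^{-n}$. The product in
the opposite order is treated by taking adjoints. This proves \eqref{eq:prod}.

We may assume $m\geq2$. Put $\varepsilon:=2^{-m}$, let $\Psi\in\Ran E_m$ be a
unit vector, and define for $1\leq s\leq2^m$
$$
\Phi^b:=e^{-sH}E_0Y^b\Psi,\qquad Z(s):=\Big(\sum_b\|\Phi^b\|^2\Big)^{1/2}.
$$
We will estimate $Z(2^m)$. We may assume that $Z$ does not vanish identically,
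and then it is positive. Fix a smooth non-increasing $\chi$ with $\chi=1$ on
$[0,3/2]$ and $\chi=0$ on $[2,\infty)$. For $q>0$ let
$$
\vartheta(q):=\chi(4q)-\chi(q/\varepsilon),\qquad
f(q):=2s\,e^{-2sq}\vartheta(q).
$$
Then $0\leq\vartheta\leq1$, $\supp\vartheta\subset(\varepsilon,1/2]$, and
\begin{equation}\label{eq:F0}
0\leq F(0)\leq1,\qquad 1-F(0)\leq4s\varepsilon+e^{-s/2}.
\end{equation}
The function $F$ is the convolution of $(1-it/(2s))^{-1}$ with the Fourier
transform of $\chi(4|q|)-\chi(|q|/\varepsilon)$, and the $L^1$ norm of the latter
is bounded uniformly in $\varepsilon$. Hence $\|F'\|_1\leq C$ and
$\|F''\|_1\leq C/s$.

Suppose $2^n\leq s\leq2^{n+1}$ with $n<m$. We may apply \eqref{eq:prod} at every
scale $l\leq n$, and $r_l\leq2^{n-l}r_n$. Therefore
\begin{equation}\label{eq:err}
\|e^{-sH}E_0[\Sigma^a[g],Y^b]\Psi\|\leq Cr_n+C\sum_{l<n}e^{-2^{n-l-1}}r_l
\leq Cr_n .
\end{equation}
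Because of the support of $\vartheta$ we have $j^a(f)\Psi=0$ and
$E_1j^a(f)(1-E_0)=0$. Using (c), \eqref{eq:err}, and
$\|(1-E_1)\Phi^c\|\leq Ce^{-s/2}\leq Cr_n$, we find
$$
2s\,E_1j^a(e^{-sq}\vartheta)\Phi^b=e^{-sH}E_1[j^a(f),Y^b]\Psi
=iF(0)\epsilon_{abc}\Phi^c+O(r_n).
$$
Now $\sum_{a,b}\|\epsilon_{abc}\Phi^c\|^2=2Z^2$ and
$\|e^{-sq}\vartheta\|_2^2\leq1/(2s)$. Thus (a) gives
$$
-ZZ'=\sum_b\la\Phi^b,H\Phi^b\ra
\geq2s\Delta\sum_{a,b}\|j^a(e^{-sq}\vartheta)\Phi^b\|^2
\geq\frac{\Delta}{s}\big(F(0)^2Z^2-Cr_nZ\big).
$$
By \eqref{eq:F0} and $Z\leq C$ this implies
$(s^\Delta Z)'\leq8\varepsilon\,s^\Delta Z+Cs^{\Delta-1}r_n$. We integrate from
$1$ to $2^m=1/\varepsilon$ and then interchange the sums, using $\Delta<1$:
$$
2^{\Delta m}Z(2^m)\leq C\Big(1+\sum_{n<m}2^{\Delta n}r_n\Big)
\leq C\Big(1+\sum_{l<m}a_l\,2^{\Delta l}\|Y\|_l\Big).
$$
Since $\|E_m(\ee\cdot Y)\Psi\|\leq3Z(2^m)$ for $|\ee|=1$, the lemma follows.
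\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
If $0<\ell\leq1/2$, then $(1-\ell)^2+\ell/4\leq1-5\ell/4$. By
Lemma~\ref{lem:gap}, a bound $2a_n\leq1-\ell$ thus improves to $1-5\ell/4$ after
$C/\ell$ further scales. Starting from (d) and summing a geometric series, we
obtain $2a_n\leq1/2$ for $n\geq n_0+C/\lambda$. From there on the lemma gives
$2a_m\leq a_n+\eta$. Hence for any $a_*>0$ depending only on $\Delta$ and $M$, a
bounded number of further steps yields an integer $n_*$ with
\begin{equation}\label{eq:small}
1\leq n_*\leq n_0+C/\lambda\qquad\text{and}\qquad a_n\leq a_*\quad(n\geq n_*).
\end{equation}

We now absorb the tail of the sum in \eqref{eq:shell}, as in \cite{HH12}. Let
$0<\gamma\leq\Delta$ and $z_m:=2^{\gamma m}\|Y\|_m$. Suppose $n$ is such that
\begin{equation}\label{eq:tail}
C_1\sum_{n\leq l<m}a_l\,2^{-(\Delta-\gamma)(m-l)}\leq1/2\qquad\text{for all }m .
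\end{equation}
Then \eqref{eq:shell} gives
$\max_{l\leq m}z_l\leq C2^n+\frac12\max_{l\leq m}z_l$, so that $z_m\leq C2^n$ for
all $m$.

First take $Y=\Sigma$ and $\gamma=\Delta/2$. If $a_*$ is small enough, then
\eqref{eq:tail} holds with $n=n_*$, and we get $a_m\leq C2^{n_*-\Delta m/2}$.
This decay implies \eqref{eq:tail} with $\gamma=\Delta$ and some $n\leq Cn_*$.
Taking $Y=X$ we conclude that $2^{\Delta m}\|X\|_m\leq C2^{Cn_*}$, and
\eqref{eq:small} finishes the proof.
\end{proof}

\section{Applications}
\label{sec:app}

A band of electrons is described by a bounded self-adjoint operator $T$ in a
separable Hilbert space $\mathfrak h$, the energy measured from the Fermi level.
The impurity is coupled to a unit vector $u\in\mathfrak h$. Let $\nu$ be the
spectral measure of $T$ for $u$. We assume that
\begin{equation}\label{eq:metal}
\nu\text{ has a $C^\infty$ density near $0$, whose value $\rho$ at $0$ is
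positive.}
\end{equation}
An example is nearest neighbor hopping on $\ell^2(\Z^d)$ with $u=\delta_0$, if
the Fermi level lies in the band and is not a critical value of the dispersion
relation. Another is a flat band with a sharp cut-off.

The algebra of observables is
$M_2(\C)\otimes{\rm CAR}(\mathfrak h\otimes\C^2\otimes\C^k)$. The first factor
contains the impurity spin $S^a=\sigma^a/2$, where the $\sigma^a$ are the Pauli
matrices. The second is generated by creation and annihilation operators
$c^*(\psi)$ and $c(\psi)$, with $c^*$ linear in $\psi$. The second quantization
$\dG(A)$ of a trace class operator belongs to the algebra, and
$\|\dG(A)\|\leq\|A\|_1$. With $\mathsf s^a:=\frac12\sigma^a\otimes1$ on
$\C^2\otimes\C^k$, the Hamiltonian is formally
$$
\dG(T)+V-hS^3,\qquad
V:=J\sum_aS^a\,\dG\big(|u\ra\la u|\otimes\mathsf s^a\big).
$$
That is, the dynamics $\alpha^h_t$ is the perturbation of the free dynamics by the
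bounded operator $V-hS^3$, see \cite[Section 5.4.1]{BR}. We write $\alpha_t$ if
$h=0$. A ground state is an invariant state whose GNS Hamiltonian is
non-negative. A positive energy representation is a representation of the algebra
in which $\alpha_t$ is implemented by a group $e^{itH}$ with $\inf\sigma(H)=0$.
If $\omega_\beta$ is the KMS state of $\alpha_t$ at inverse temperature $\beta$,
the susceptibility of the impurity is
$$
\chi_{\rm imp}(\beta):=\int_0^\beta\omega_\beta(S^3\alpha_{i\tau}(S^3))\,d\tau .
$$
It equals $\beta/4$ if $J=0$. From now on constants depend only on $\nu$ and $k$.

\begin{theorem}\label{thm:kondo}
Assume \eqref{eq:metal}, let $k\geq1$, and put $\Delta=2/(k+2)$. There exist
$J_0>0$ and $C$ such that the following holds for $0<J\leq J_0$, with
$\xi=e^{C/J}$.
\begin{itemize}
\item[(i)] In every positive energy representation and for all $\varepsilon>0$,
$$
\|1_{[0,\varepsilon]}(H)\,S^a\,1_{[0,\varepsilon]}(H)\|\leq(\xi\varepsilon)^\Delta .
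$$
\item[(ii)] Let $\omega$ be a ground state of $\alpha_t$ with GNS vector $\Omega$.
Then $\omega(S^a)=0$ and
$$
\la S^a\Omega,e^{-\tau H}S^a\Omega\ra\leq C(\xi/\tau)^{4/(k+2)}\qquad(\tau>0).
$$
\item[(iii)] Let $0<\xi h\leq1/2$. Every ground state $\omega$ of $\alpha^h_t$
satisfies
$$
0\leq\omega(S^3)\leq C\begin{cases}\xi h,&k=1,\\
\xi h\,\log(1/(\xi h)),&k=2,\\ (\xi h)^{2/k},&k\geq3.\end{cases}
$$
\item[(iv)] The Curie constant vanishes:
$\lim_{\beta\to\infty}\chi_{\rm imp}(\beta)/\beta=0$.
\end{itemize}
\end{theorem}

\begin{proof}
We obtain (i) from Theorem~\ref{thm:abstract} with $X=S$, and then deduce the
other statements. We assume $J\leq1$ throughout.

\medskip\noindent
\emph{Splitting the band.} Choose $\kappa>0$ and a real $v\in C_0^\infty(\R)$
such that $\nu':=\nu-v(p)^2dp$ is a non-negative measure supported in
$\{|p|\geq\kappa\}$. Then $v(0)^2=\rho$. We restrict the representation to the
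fields over the cyclic subspace of $u$, which is $L^2(\nu)$. The map
$\psi\mapsto\psi v\oplus\psi$ embeds this space isometrically into
$L^2(\R)\oplus L^2(\nu')$ and commutes with multiplication by $p$. We represent
the fields over the orthogonal complement on the Fock space of their Fermi sea,
tensor the old fields with the parity operator of that space, and add its free
Hamiltonian to $H$. The result is a positive energy representation of the
enlarged system, and (i) for it implies (i) for the original one. So we may
assume
$$
\mathfrak h=L^2(\R)\oplus L^2(\nu'),\qquad T=p,\qquad u=v\oplus1 .
$$

The operator $H_0:=H-V-\inf\sigma(H-V)$ is non-negative and implements the free
dynamics. Moreover $\|H-H_0\|\leq2\|V\|\leq CJ$. We apply Lemma~\ref{lem:fock} to
$H_0$ and the fields over $L^2(\nu')$, and write $\HH=\FF\otimes\HH'$. Let $N$ be
the number of particles and holes in $\FF$, and let $\tilde S^a$ be their total
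spin. These operators commute with $H_0$, each $\tilde S^a$ commutes with $N$,
and
\begin{equation}\label{eq:N}
|\ee\cdot\tilde S|\leq N/2,\qquad\|N\Phi\|\leq\kappa^{-1}\|H_0\Phi\| .
\end{equation}
The $S^a$ act only on $\HH'$, and the fields over $L^2(\R)$ have the form
$(-1)^N\otimes B$. Both therefore commute with $\tilde S$. Put $I:=S+\tilde S$.

\medskip\noindent
\emph{The currents.} For $\psi\in C_0^\infty(\R)\otimes\C^{2k}$ the norm
$\|[V,c(e^{-itp}\psi)]\|$ decays rapidly in $t$. By Cook's argument and density,
the norm limit
$$
B_+:=\lim_{t\to\infty}e^{itH}e^{-itH_0}Be^{itH_0}e^{-itH}
$$
exists for all $B$ in the CAR algebra over $L^2(\R)\otimes\C^{2k}$. The map
$B\mapsto B_+$ is a $*$-morphism, and $c(\psi)_+(t)=c(e^{itp}\psi)_+$.

Let $D:=-i\partial_p$ on $L^2(\R)$ and $D:=0$ on $L^2(\nu')$. With $F$ as in
\eqref{eq:Fg} we have $(F(D)\psi)(p)=\int f(q)\psi(p+q)\,dq$ on $L^2(\R)$. Fix a
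real $\theta\in C_0^\infty(\R)$ which equals $1$ on $[-3,3]$ and within distance
$1$ of $\supp v$. The operator $A_f:=\theta F(D)\theta$ on $L^2(\R)$ has a smooth
kernel of compact support, so it is trace class. Define
$$
j_0^a(f):=\dG(A_f\otimes\mathsf s^a),\qquad j^a(f):=j_0^a(f)_+ .
$$
Then \eqref{eq:cov} holds, and Lemma~\ref{lem:sug} gives hypotheses (a) and (b).

\medskip\noindent
\emph{The conservation law.} Consider polynomials in $S$ and in fields whose
orbital part is $v$, $Dv$, or $0\oplus1$. For a symmetric one particle operator
$A$ let $d(A)$ be the derivation given by $c^*(\psi)\mapsto c^*(A\psi)$,
$c(\psi)\mapsto-c(A\psi)$, and $S\mapsto0$. Put
$$
d_0^a:=d(1_{L^2(\R)}\otimes\mathsf s^a),\qquad d_1^a:=d(D\otimes\mathsf s^a),
\qquad\delta^a:=d_0^a+[I^a,\,\cdot\,].
$$
The $\delta^a$ generate the simultaneous rotations of all spins, so
$\delta^aV=0$. Hence $[V,I^a]=d_0^aV$ and $\partial_tI^a(t)=i(d_0^aV)(t)$ as
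forms on $D(H)$. We define
\begin{equation}\label{eq:Sigma}
\Sigma^a:=I^a-i\,d_1^aV .
\end{equation}
By \eqref{eq:N} this is a vector operator, with a bound that does not depend on
$J$ or on the representation. From $\delta^aV=0$ and
$[\delta^a,d_1^b]=i\epsilon_{abc}d_1^c$ we get
$\delta^a\Sigma^b=i\epsilon_{abc}\Sigma^c$.

Let $f_t:=e^{itq}f$, so that $e^{-itH_0}j_0^a(f)e^{itH_0}=j_0^a(f_t)$. On $v$ and
on $Dv$ the operators $A_{f_t}$ and $A_{f_t}^*$ agree with $F(t+D)$ and
$\overline F(t+D)$. Taylor's formula gives
$$
\|(F(t+D)-F(t)-F'(t)D)v\|\leq\int|F''(t+x)|\;\|1_{\{|D|\geq|x|\}}Dv\|\,dx ,
$$
and the same for $\overline F$. The last norm decays rapidly in $x$. It follows
that
$$
[j_0^a(f_t),V]=F(t)\,d_0^aV+F'(t)\,d_1^aV+R_t,\qquad
\int\|R_t\|\,dt\leq C\|F''\|_1 .
$$
We insert this into Cook's formula
$j^a(f)=j_0^a(f)-i\int_0^\infty[j_0^a(f_t),V](t)\,dt$. The first of the three
terms yields
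$$
-\int_0^\infty F(t)\,\partial_tI^a(t)\,dt=F(0)I^a+\int_0^\infty F'(t)I^a(t)\,dt .
$$
Therefore, on $D(H)$,
\begin{equation}\label{eq:cons}
j^a(f)+\Sigma^a[g]=j_0^a(f)+F(0)I^a+R,\qquad\|R\|\leq C\|F''\|_1 .
\end{equation}
For $\psi=v$ and $\psi=Dv$ we have
$\|(F(D)-F(0))\psi\|\leq\|F'\|_\infty\|D\psi\|\leq C\|F''\|_1$, and the same for
$\overline F$. Also $j_0^a(f)$ commutes with $I$. So for $Y=S$ and $Y=\Sigma$,
$$
[j_0^a(f)+F(0)I^a,Y^b]=F(0)\,\delta^aY^b+O(\|F''\|_1)
=iF(0)\epsilon_{abc}Y^c+O(\|F''\|_1)
$$
as forms on $D(H)$, with a bounded remainder. Together with \eqref{eq:cons} this
proves (c).

\medskip\noindent
\emph{The Knight shift.} Let $n_0$ be the least integer with $2^{-n_0}\leq J$,
and let $\Phi\in\Ran E_{n_0}$ be a unit vector. Then $\|H_0\Phi\|\leq CJ$. Since
$N\leq N^2$, \eqref{eq:N} gives $|\la\Phi,\tilde S^a\Phi\ra|\leq CJ^2$. Next,
$$
d_1^aV=J\sum_bS^b\,\dG\big(|Dv\ra\la u|\otimes\mathsf s^a\mathsf s^b
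-|u\ra\la Dv|\otimes\mathsf s^b\mathsf s^a\big).
$$
Let $\psi$ and $\phi$ be products of $u$ or $Dv$ with a unit vector in $\C^{2k}$,
and let $\psi_\pm:=1_{\{\pm p>0\}}\psi$. We split $\psi_\pm$ at
$|p|=\delta:=J^{2/3}$, which is less than $\kappa$ for small $J$. The first part
of Lemma~\ref{lem:fock} gives
$$
\|c(\psi_+)\Phi\|+\|c^*(\psi_-)\Phi\|
\leq C\delta^{1/2}+C\|1_{[\delta,\infty)}(H_0)\Phi\|\leq CJ^{1/3}.
$$
In view of the identity
$$
c^*(\psi)c(\phi)=\la\phi_-,\psi_-\ra+c^*(\psi)c(\phi_+)+c^*(\psi_+)c(\phi_-)
-c(\phi_-)c^*(\psi_-),
$$
we may replace each $c^*(\psi)c(\phi)$ in $\la\Phi,(d_1^aV)\Phi\ra$ by
$\la\phi_-,\psi_-\ra$, with a total error $O(J^{4/3})$. Now
${\rm tr}(\mathsf s^a\mathsf s^b)=k\delta_{ab}/2$ and
$$
\la u_-,(Dv)_-\ra-\la(Dv)_-,u_-\ra=-2i\int_{-\infty}^0vv'\,dp=-i\rho .
$$
Inserting this into \eqref{eq:Sigma} we obtain
$$
\la\Phi,\Sigma^a\Phi\ra=(1-k\rho J/2)\,\la\Phi,S^a\Phi\ra+O(J^{4/3}).
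$$
Since $\|\ee\cdot S\|=1/2$, hypothesis (d) holds with $\lambda=k\rho J/4$ for
small $J>0$. This is the only place where the sign of $J$ enters. As
$n_0+1/\lambda\leq C/J$, Theorem~\ref{thm:abstract} now gives (i).

\medskip\noindent
\emph{Proof of (ii).} Letting $\varepsilon\to0$ in (i) gives $\omega(S^a)=0$. By
(i) the spectral measure of $H$ for $S^a\Omega$ assigns to $[0,\varepsilon]$ a
mass of at most $(\xi\varepsilon)^{2\Delta}$. Its Laplace transform is therefore
at most $\Gamma(2\Delta+1)(\xi/\tau)^{2\Delta}$.

\medskip\noindent
\emph{Proof of (iii).} We add $hS^3$ and a constant to the GNS Hamiltonian of
$\omega$. This gives a positive energy representation of $\alpha_t$ in which the
GNS vector $\Omega$ minimizes $H-hS^3$. By (i) the minimum is at most $0$, so that
\begin{equation}\label{eq:min}
0\leq\la\Omega,H\Omega\ra\leq h\,\omega(S^3).
\end{equation}
Put $t_l:=2^l(\xi h)^{1/(1-\Delta)}$ and $m_l:=\min\{1,t_l^\Delta\}$. Let $\Pi_0$
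be the spectral projection of $\xi H$ for $[0,t_0]$, and for $l\geq1$ let $\Pi_l$
be the one for $(t_{l-1},t_l]$. We expand $\la\Omega,S^3\Omega\ra$ in these shells
and group the terms by the larger index. Then (i) gives
$\omega(S^3)\leq2\sum_lm_l\|\Pi_l\Omega\|$, and hence
$$
2h\,\omega(S^3)\leq4hm_0+\la\Omega,H\Omega\ra+8\xi h^2\sum_{l\geq1}m_l^2/t_l .
$$
By \eqref{eq:min} we get
$\omega(S^3)\leq4t_0^\Delta+8\xi h\sum_{l\geq1}m_l^2/t_l$. The sum is $O(1)$ for
$k=1$, $O(\log(1/t_0))$ for $k=2$, and $O(t_0^{2\Delta-1})$ for $k\geq3$. Since
$\Delta/(1-\Delta)=2/k$, this is (iii).

\medskip\noindent
\emph{Proof of (iv).} We return to the original bounded $T$. The Dyson series
shows that $t\mapsto\alpha_t(S^3)$ is entire. The function
$G_\beta(\tau):=\omega_\beta(S^3\alpha_{i\tau}(S^3))$ is non-negative and convex
on $[0,\beta]$, symmetric about $\beta/2$, and at most $1/4$. Thus
$$
0\leq\chi_{\rm imp}(\beta)/\beta\leq\tau/(2\beta)+G_\beta(\tau)\qquad
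(0<\tau\leq\beta/2).
$$
Every weak-$*$ limit point of $\omega_\beta$ as $\beta\to\infty$ is a ground state
\cite[Proposition 5.3.23]{BR}. By (ii),
$\limsup_{\beta\to\infty}G_\beta(\tau)\leq C(\xi/\tau)^{2\Delta}$. It remains to
let $\tau\to\infty$.
\end{proof}

\appendix

\section{Appendix}
\label{sec:appendix}

Let $c(\psi)$, $\psi\in\mathfrak g$, be a representation of the canonical
anticommutation relations on $\HH$. Suppose that
$e^{itH}c(\psi)e^{-itH}=c(e^{itT}\psi)$, where $H\geq0$ and $T$ are self-adjoint.
The first lemma is a standard argument from the theory of asymptotic fields,
compare \cite{HK68}.

\begin{lemma}\label{lem:fock}
Let $\delta>0$. If $\psi\in\Ran1_{[\delta,\infty)}(T)$, then $c(\psi)$ vanishes on
$\Ran1_{[0,\delta)}(H)$. The same holds for $c^*(\psi)$ if
$\psi\in\Ran1_{(-\infty,-\delta]}(T)$.

If $|T|\geq\delta$, then $\HH=\FF\otimes\HH'$, where $\FF$ is the Fock space of
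particles and holes over the Fermi sea of $T$. The fields act on the first
factor, and $H=\dG(|T|)\otimes1+1\otimes H'$ with $H'\geq0$.
\end{lemma}

\begin{proof}
By covariance the operators in the first statement lower the energy by at least
$\delta$, which proves that statement. If $|T|\geq\delta$, let $\HH'$ be their
common kernel. It is invariant under $e^{itH}$. The closed subspace which the
fields generate from $\HH'$ has the asserted form. Its orthogonal complement is
invariant under the fields and under $e^{itH}$. Any vector in the complement whose
energy is within $\delta/2$ of the bottom of the spectrum there belongs to
$\HH'$. So the complement is trivial.
\end{proof}

For the second lemma we use the positivity of the coset Hamiltonian in the
Sugawara construction \cite{GKO86,GO86}, in the following form. Consider fermion
modes $c_n$, $n\in\Z$, each with $2k$ components, on the Fock space in whose vacuum
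the modes $n<0$ are filled. Let $N_n$ be the number of particles in mode $n$ if
$n\geq0$, and the number of holes if $n<0$. The operators
$\mathcal J^a_m=\sum_nc_n^*\mathsf s^ac_{n+m}$ represent the affine algebra of
$su(2)$ at level $k$, and
\begin{equation}\label{eq:gko}
\frac1{k+2}\sum_a\Big((\mathcal J^a_0)^2
+2\sum_{m>0}(\mathcal J^a_m)^*\mathcal J^a_m\Big)
\leq\sum_n|n+\tfrac12|\,N_n .
\end{equation}

\begin{lemma}\label{lem:sug}
Let $\mathfrak g=L^2(\R)\otimes\C^2\otimes\C^k$ and $T=p$. Put
$j^a(f)=\dG(A_f\otimes\mathsf s^a)$ with $A_f$ as in Section~\ref{sec:app}. Then
for $\Phi\in\Ran1_{[0,1]}(H)$,
$$
\frac2{k+2}\sum_a\|j^a(f)\Phi\|^2\leq\|f\|_2^2\,\la\Phi,H\Phi\ra,\qquad
[j^a(f),j^a(f)^*]\Phi=\frac k2\,\|q^{1/2}f\|_2^2\,\Phi .
$$
\end{lemma}

\begin{proof}
Let $L$ be a positive integer and consider the vectors with no particles or holes
outside $-L\leq n<L$. On them $\mathcal J_m^a$, $m>0$, acts as the truncated sum
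$\mathcal J^a_{m,L}$ over $-L\leq n<n+m<L$. These vectors carry a faithful
representation of the matrix algebra generated by the modes $-L\leq n<L$. By
\eqref{eq:gko} the inequality
\begin{equation}\label{eq:gkoL}
\frac2{k+2}\sum_a\sum_{m>0}(\mathcal J^a_{m,L})^*\mathcal J^a_{m,L}
\leq\sum_{-L\leq n<L}|n+\tfrac12|\,N_n
\end{equation}
holds in that algebra, and hence in each of its representations.

Put $\delta:=2/L$, $\Lambda_n:=[n\delta,(n+1)\delta)$, and
$c_n:=c(\delta^{-1/2}1_{\Lambda_n})$. Let $P$ be the projection onto the functions
which are constant on each $\Lambda_n$. As $L\to\infty$, $PA_fP\to A_f$ in trace
norm. The kernel of $A_f$ is $\theta(p)f(p'-p)\theta(p')$. By
Lemma~\ref{lem:fock}, $c_n\Phi=0$ for $n\geq L$ and $c_n^*\Phi=0$ for $n<-L$.
Therefore, once $\delta<\inf\supp f$,
$$
\dG(PA_fP\otimes\mathsf s^a)\Phi=\delta\sum_{m>0}f_m\,\mathcal J^a_{m,L}\Phi,
\qquad f_m:=\delta^{-2}\int_{\Lambda_0}\int_{\Lambda_m}f(p'-p)\,dp'\,dp .
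$$
Jensen's inequality gives $\delta\sum_m|f_m|^2\leq\|f\|_2^2$. By the Schwarz
inequality and \eqref{eq:gkoL}, the first assertion will follow from
\begin{equation}\label{eq:limsup}
\limsup_{L\to\infty}\sum_{-L\leq n<L}\delta\,|n+\tfrac12|\,\la\Phi,N_n\Phi\ra
\leq\la\Phi,H\Phi\ra .
\end{equation}
Let $p_n:={\rm dist}(\Lambda_n,0)=\delta(|n+\frac12|-\frac12)$.
Lemma~\ref{lem:fock}, applied to the fields over $\{|p|\geq\delta\}$, gives
$\sum_np_n\la\Phi,N_n\Phi\ra\leq\la\Phi,H\Phi\ra$. Fix an integer $l\geq1$. The
terms in \eqref{eq:limsup} with $|n+\frac12|<l$ add up to $O(\delta)$, and for the
others $\delta|n+\frac12|\leq(1+1/l)p_n$. Since $l$ is arbitrary,
\eqref{eq:limsup} follows.

The operator $F(D)$ is normal, it shifts by less than $1$, and $\theta=1$ on
$[-3,3]$. So the kernel of $[A_f,A_f^*]$ is supported in
$\{p,p'\geq2\}\cup\{p,p'\leq-2\}$. By Lemma~\ref{lem:fock}, the second
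quantization of the first block annihilates $\Phi$, and that of the second block
multiplies $\Phi$ by its trace. The trace of the second block on $L^2(\R)$ is
$$
\iint|A_f(p,p')|^2\big(1_{\{p<0\}}-1_{\{p'<0\}}\big)\,dp\,dp'
=\int q\,|f(q)|^2\,dq .
$$
Since ${\rm tr}((\mathsf s^a)^2)=k/2$, this proves the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Af90} I. Affleck, A current algebra approach to the Kondo effect,
Nucl. Phys. B 336 (1990), 517.

\bibitem{AL91} I. Affleck and A. W. W. Ludwig, Critical theory of overscreened
Kondo fixed points, Nucl. Phys. B 360 (1991), 641.

\bibitem{ACCN88} M. Aizenman, J. T. Chayes, L. Chayes, and C. M. Newman,
Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts
models, J. Stat. Phys. 50 (1988), 1.

\bibitem{A70} P. W. Anderson, A poor man's derivation of scaling laws for the
Kondo problem, J. Phys. C 3 (1970), 2436.

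\bibitem{A80} N. Andrei, Diagonalization of the Kondo Hamiltonian, Phys. Rev.
Lett. 45 (1980), 379.

\bibitem{AD84} N. Andrei and C. Destri, Solution of the multichannel Kondo
problem, Phys. Rev. Lett. 52 (1984), 364.

\bibitem{BA98} V. Barzykin and I. Affleck, The screening cloud in the $k$-channel
Kondo model: perturbative and large-$k$ results, Phys. Rev. B 57 (1998), 432,
arXiv:cond-mat/9708039.

\bibitem{BGJ15} G. Benfatto, G. Gallavotti, and I. Jauslin, Kondo effect in a
fermionic hierarchical model, J. Stat. Phys. 161 (2015), 1203, arXiv:1506.04381.

\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum
Statistical Mechanics 2}, second edition, Springer, 1997.

\bibitem{EK92} V. J. Emery and S. Kivelson, Mapping of the two-channel Kondo
problem to a resonant-level model, Phys. Rev. B 46 (1992), 10812.

\bibitem{GJ15} G. Gallavotti and I. Jauslin, Kondo effect in the hierarchical
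$s$-$d$ model, J. Stat. Phys. 161 (2015), 1231, arXiv:1507.05678.

\bibitem{GKO86} P. Goddard, A. Kent, and D. Olive, Unitary representations of the
Virasoro and super-Virasoro algebras, Comm. Math. Phys. 103 (1986), 105.

\bibitem{GO86} P. Goddard and D. Olive, Kac-Moody and Virasoro algebras in
relation to quantum physics, Int. J. Mod. Phys. A 1 (1986), 303.

\bibitem{HH12} D. Hasler and I. Herbst, Uniqueness of the ground state in the
Feshbach renormalization analysis, Lett. Math. Phys. 100 (2012), 171.

\bibitem{HK68} R. H{\o}egh-Krohn, Asymptotic fields in some models of quantum
field theory I, J. Math. Phys. 9 (1968), 2075.

\bibitem{KZ84} V. G. Knizhnik and A. B. Zamolodchikov, Current algebra and
Wess-Zumino model in two dimensions, Nucl. Phys. B 247 (1984), 83.

\bibitem{K64} J. Kondo, Resistance minimum in dilute magnetic alloys, Prog.
Theor. Phys. 32 (1964), 37.

\bibitem{NB80} Ph. Nozi\`eres and A. Blandin, Kondo effect in real metals,
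J. Physique 41 (1980), 193.

\bibitem{PBM26} N. Paris, O. Bouverot-Dupuis, and C. Mora, Monte Carlo solution
of the Kondo model, arXiv:2607.07797.

\bibitem{SD85} H. Spohn and R. D\"umcke, Quantum tunneling with dissipation and
the Ising model over $\R$, J. Stat. Phys. 41 (1985), 389.

\bibitem{TW84} A. M. Tsvelick and P. B. Wiegmann, Solution of the $n$-channel
Kondo problem (scaling and integrability), Z. Phys. B 54 (1984), 201.

\bibitem{W80} P. B. Wiegmann, Exact solution of $s$-$d$ exchange model at $T=0$,
JETP Lett. 31 (1980), 364.

\bibitem{W75} K. G. Wilson, The renormalization group: critical phenomena and the
Kondo problem, Rev. Mod. Phys. 47 (1975), 773.

\end{thebibliography}

\end{document}
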